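\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ep}{\varepsilon}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\step}[1]{\medskip{\sl #1}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sharp weak-strong stability for Vlasov-Poisson]{Sharp weak-strong stability around homogeneous equilibria of the one dimensional Vlasov-Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


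\begin{abstract}
Hauray proved that, in dimension one, the distance $W_1$ between a solution of the Vlasov-Poisson equation with bounded density and any measure solution is controlled by its initial value. The factor in his estimate is at least exponential in time. We improve it when the first solution is a homogeneous equilibrium. If the equilibrium is Penrose stable, the factor is $C(1+t)$ up to time $T$, provided that the initial distance in $W_p$ is below $T^{-2-3/p}$, up to a logarithm. The linear factor is optimal, and so is the exponent $2+3/p$, for every $p\in[1,\infty]$. Without any smallness assumption the factor is polynomial. For an equilibrium which may be unstable, the best exponential rate is exactly that of the linearized equation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The particle system and the Vlasov-Poisson equation}

We consider electrons on the torus $\T=\R/\Z$ in a uniform neutralizing background. The potential $W$ and the force $K=-W'$ are the periodic functions given for $|x|<1$ by
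\[
W(x)=\frac{x^2-|x|}2,\qquad K(x)=\frac12\sign(x)-x,\qquad K(0)=0 .
\]
Thus $K'=\delta_0-1$. The motion of $N$ particles is governed by
\begin{equation}\label{eq:N}
\dot X_i=V_i,\qquad \dot V_i=\frac1N\sum_{j=1}^N K(X_i-X_j),
\end{equation}
and the Vlasov-Poisson equation reads
\begin{equation}\label{eq:VP}
\partial_t\nu+v\,\partial_x\nu+\partial_v(E\nu)=0,\qquad E(t,x)=\int K(x-y)\,\rho_t(dy),
\end{equation}
where $\rho_t$ is the position marginal of $\nu_t$.

By a \emph{measure solution} we mean a weakly continuous family $(\nu_t)_{t\ge0}$ of probabilities on $\T\times\R$, with finite first moment, which solves~\eqref{eq:VP} in the sense of distributions. We use three facts from \cite[Theorem 1.7, Lemmas 1.3 and 1.5]{Hau}. Every probability with finite first moment is the initial value of a measure solution. The empirical measure $\mu^N_t$ of a solution of~\eqref{eq:N} is a measure solution. Finally, every measure solution is the law of a process $Z_t=(X_t,V_t)$ whose trajectories solve $\dot X_t=V_t$, $\dot V_t=E(t,X_t)$ in integral form.

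\subsection{About weak-strong stability for large times}

Let $W_p$ be the Wasserstein distance of order $p$ on $\T\times\R$. The main theorem of Hauray \cite{Hau} states that if $f$ is a solution with bounded density $\rho^f$, then every measure solution satisfies
\begin{equation}\label{eq:Hau}
W_1(\nu_t,f_t)\le e^{a(t)}\,W_1(\nu_0,f_0),\qquad a(t)=\sqrt2\,t+8\int_0^t\|\rho^f_s\|_\infty\,ds .
\end{equation}
This implies the mean-field limit, first obtained by Trocheris \cite{Tro}. The estimate has since been adapted to ions and to the quasineutral limit \cite{HI}, to noisy particles \cite{HS} and to numerical schemes \cite{BCH}.

Even if $f$ is the Maxwellian, \eqref{eq:Hau} controls a perturbation of size $\delta$ only for a time of order $\log(1/\delta)$. Such a restriction is necessary near unstable equilibria, see Han-Kwan and Nguyen \cite{HN}. Near stable ones, the closest earlier work is that of Caglioti and Rousset \cite{CR1,CR2}. For smooth interactions, they proved that particles remain close to a nonlinearly stable state for times of order $N^{1/8}$. For smooth interactions near thermal equilibrium, see also \cite{DSR}. The theory of Landau damping \cite{MV} allows the Coulomb force and all times, but it requires very regular perturbations \cite{Bed}. We do not know of a published subexponential version of~\eqref{eq:Hau} for measure solutions.

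\subsection{Homogeneous equilibria}

Throughout, $F(v)$ is a probability density of class $C^3$ such that
\[
|F|+|F'|+|F''|+|F'''|\le C\omega,\qquad \omega(v):=(1+|v|)^{-4}.
\]
We view it as a stationary solution on $\T\times\R$. Unless otherwise stated, the positive constants $c,C$ depend only on $F$. Set $\hat F(\xi)=\int F(v)e^{-2\pi i\xi v}dv$ and
\[
\mathcal D(k,\lambda)=1+\int_0^\infty e^{-\lambda t}\,t\hat F(kt)\,dt,\qquad k\in\Z\setminus\{0\},\quad \re\lambda\ge0 .
\]
The equilibrium is \emph{Penrose stable} if $\mathcal D$ has no zero \cite{Pen}. This is the case of the Maxwellian. In general, we denote by $\lambda_F$ the supremum of the real parts of the zeros, with $\lambda_F=0$ if there is none.

The linearized equation is governed by the kernel
\[
G(t,x)=\sum_{k\ne0}t\hat F(kt)e^{2\pi ikx},\qquad
\int_0^\infty\|G(t)\|_\infty\,dt\le\sum_{k\neq0}\frac1{k^2}\int|\xi\hat F(\xi)|\,d\xi<\infty .
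\]
We write $*$ for the convolution on $\T$ and $\star$ for the convolution on $\R^+\times\T$. The following fact is classical.

\begin{lem}\label{lem:res}
There is a kernel $\GG$ such that $u+G\star u=S$ is solved by $u=S+\GG\star S$. One has $e^{-\lambda t}\GG\in L^1(\R^+\times\T)$ for all $\lambda>\lambda_F$, and also for $\lambda=0$ if $F$ is Penrose stable.
\end{lem}

\subsection{A weak-strong stability estimate with linear growth}

Our main result is the following.

\begin{thm}\label{thm:main}
Assume that $F$ is Penrose stable. Let $p\in[1,\infty]$ and $T\ge3$. Every measure solution such that
\begin{equation}\label{eq:small}
W_p(\nu_0,F)\le c\,T^{-2-3/p}\,(\log T)^{-12}
\end{equation}
satisfies
\begin{equation}\label{eq:lin}
\forall\, t\in[0,T],\qquad W_1(\nu_t,F)\le C\,(1+t)\,W_1(\nu_0,F).
\end{equation}
\end{thm}

Neither of the two powers of time can be improved.

\begin{thm}\label{thm:opt}
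{\rm i)} For every $F$ and $T>0$, there are solutions with $W_\infty(\nu_0,F)$ positive and arbitrarily small such that $\sup_{t\le T}W_1(\nu_t,F)\ge c\,T\,W_1(\nu_0,F)$.

{\rm ii)} Let $F(v)=(2\pi)^{-1/2}e^{-v^2/2}$. For all $\Lambda\ge C$ and $T\ge C\Lambda^3$, there is a measure solution such that, for all $p\in[1,\infty]$,
\[
0<W_p(\nu_0,F)\le C\,(\Lambda/T)^{2+3/p},\qquad W_1(\nu_T,F)\ge c\,\Lambda\,T\,W_1(\nu_0,F).
\]
\end{thm}

Let us comment on these statements.
\begin{itemize}
\item A perturbation of size $\delta$ in $W_1$ obeys the linear estimate up to the time $\delta^{-1/5}$, within a logarithmic factor, and in general not longer. In $W_\infty$ this time is $\delta^{-1/2}$, the trapping time of O'Neil \cite{ON}. We do not know whether a logarithm is needed in~\eqref{eq:small}.
\item The exponent can be read on a box of sides $T^{-1}$ in $x$ and $T^{-2}$ in $v$. Its mass is of order $T^{-3}$, so that its own field deforms it in a time $T$. Rearranging the velocities inside it costs $T^{-2-3/p}$ in $W_p$.
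\item The solution $\nu$ may have atoms or infinite energy, and need not be unique. The profile $F$ need not be monotone.
\end{itemize}

\subsection{Estimates valid for all times}

The best factor in~\eqref{eq:Hau} for $f=F$ is
\[
\mathcal C(t):=\sup\Bigl\{\frac{W_1(\nu_t,F)}{W_1(\nu_0,F)}\ :\ \nu\text{ measure solution},\ \nu_0\ne F\Bigr\},
\]
and \eqref{eq:Hau} gives $\mathcal C(t)\le e^{(8+\sqrt2)t}$.

\begin{thm}\label{thm:glob}
For every $F$, one has $\lim_{t\to\infty}t^{-1}\log\mathcal C(t)=\lambda_F$. If $F$ is Penrose stable, then $\mathcal C(t)\le C\,t^5(\log t)^{12}$ for $t\ge3$.
\end{thm}

For the Maxwellian, Theorem~\ref{thm:opt} gives $\mathcal C(t)\ge c\,t^{4/3}$ for large $t$. So \eqref{eq:lin} is false without a smallness assumption. We have not determined the exact order of $\mathcal C(t)$ between these two powers.

\subsection{Mean-field limit}

The previous estimates apply to $\nu=\mu^N$, for any initial configuration of~\eqref{eq:N}. They come from a criterion which only requires counting the mass in boxes.

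Let $T\ge3$ be an integer, let $h\le1/4$ be a power of $1/2$, and set
\[
L=\log(1/h),\qquad M=1+\|\GG\|_{L^1([0,T]\times\T)},\qquad \Omega=\T\times[-1/h,1/h).
\]
If $r\in[h,1]$ is a power of $1/2$, an \emph{$r$-box} is a subset of $\Omega$ of the form $[ir,(i+1)r)\times[jr/T,(j+1)r/T)$ with $i,j\in\Z$.

\begin{prop}\label{prop:key}
There is $c_0>0$, depending only on $F$, with the following property. Assume that $M^2ThL^4\le c_0$, and let $\nu$ be a measure solution such that
\begin{equation}\label{eq:H}
\nu_0(\Omega^c)\le\frac{h^2}T,\qquad |\nu_0(Q)-F(Q)|\le\frac{hr}T\quad\text{for all $r$ and all $r$-boxes $Q$}.
\end{equation}
Then for all $t\le T$,
\[
W_1(\nu_t,F)\le CMT\,W_1(\nu_0,F),\qquad |V_t-V_0|\le CMhL^2\quad\text{almost surely}.
\]
\end{prop}

The proof uses several known ideas. As in \cite{CR1,CR2}, we compare $\nu$ with the equilibrium transported by the perturbed flow. We average the force in time and separate slow and fast encounters, as Hauray and Jabin do in \cite{HJ}. Slow encounters are handled by the argument of \cite{Hau}. Positions and velocities have different weights, as in \cite{Iac}, and the resolvent is used in physical space, as in \cite{HNR}. We also use the water-bag decomposition of a distribution, see \cite{BBBB}. The sharp exponent comes from two cancellations: one in each complete fast encounter, and one in the quadratic term of the water-bag equations, which has zero mean.

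\subsection{Propagation of molecular chaos}

For independent initial data, the criterion controls all the trajectories at once.

\begin{cor}\label{cor:chaos}
Let $F$ be Penrose stable, and let the initial data of~\eqref{eq:N} be independent with law $F$. Let $T$ be an integer with $3\le T\le cN^{1/3}(\log N)^{-3}$. With probability at least $1-1/N$, for all $t\le T$,
\[
\max_{i\le N}|V_i(t)-V_i(0)|\le C\sqrt{T/N}\,(\log N)^{5/2},\qquad W_1(\mu^N_t,F)\le CT\,W_1(\mu^N_0,F).
\]
\end{cor}

In particular, every particle stays within $C(\log N)^{-2}$ of its mean-field trajectory. We make no claim of optimality for this corollary.

\section{Proofs of the main results}

Positions are lifted to $\R$ when convenient. We write $\Pi u=u-\int_\T u\,dx$. In expectations, a prime denotes an independent copy. Since $\|K(\cdot-a)-K(\cdot-b)\|_{L^1}\le2|a-b|$, every measure solution satisfies
\begin{equation}\label{eq:EW}
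\|E(t)\|_{L^1}\le2W_1(\nu_t,F).
\end{equation}
For a point $z=(x,v)$, and for a Lipschitz path $\zeta$ on a subinterval of $[0,T]$, we set
\[
|z|_T=|x|+T|v|,\qquad \|\zeta\|_T=\sup\bigl(|\zeta|+T|\dot\zeta|\bigr),\qquad
\|\zeta\|_{BV}=\sup|\zeta|+\int|\dot\zeta| .
\]
Note that $\|\zeta\|_{BV}\le2\|\zeta\|_T$. An integration by parts gives
\begin{equation}\label{eq:abel}
\Bigl|\int_Ib\,\zeta\,dt\Bigr|\le\|\zeta\|_{BV}\ \sup_{J\subset I}\Bigl|\int_Jb\,dt\Bigr|,
\end{equation}
where $I$ and $J$ are intervals.

\subsection{Proof of Lemma~\ref{lem:res}, and two elementary lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:res}]
Convolution acts separately on each Fourier mode in $x$. For $n$ large, the part of $G$ with modes $|k|>n$ has $L^1$ norm less than $1/2$, and is inverted by a Neumann series. To each remaining mode we apply the Paley-Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS}: if $a\in L^1(\R^+)$ and $1+\int_0^\infty e^{-st}a(t)\,dt\neq0$ for $\re s\ge0$, then the resolvent kernel of $a$ is in $L^1(\R^+)$. Here $a(t)=e^{-\lambda t}t\hat F(kt)$.
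\end{proof}

\begin{lem}\label{lem:av}
Let $\phi$ be a bounded Borel function on $\T$ with zero mean. Let $Y$ be a Lipschitz path on $I\subset[0,T]$ with $|\dot Y-u|\le3/T$, where $|u|\ge6/T$. Then
\[
\Bigl|\int_I\phi(Y_t)\,\zeta_t\,dt\Bigr|\le\frac C{|u|}\|\phi\|_{L^1}\|\zeta\|_{BV}.
\]
\end{lem}

\begin{proof}
By~\eqref{eq:abel} we may take $\zeta=1$. Write $u\phi(Y)=\phi(Y)\dot Y+(u-\dot Y)\phi(Y)$. The integral of the first term is bounded by $\|\phi\|_{L^1}$, because $\phi$ has zero mean. For the second, $|u|/2\le|\dot Y|\le2|u|$ gives $\int_I|\phi(Y)|\le\frac2{|u|}(2|u|T+1)\|\phi\|_{L^1}\le5T\|\phi\|_{L^1}$.
\end{proof}

\begin{lem}\label{lem:crude}
Every measure solution satisfies
\[
W_1(\nu_t,F)\le C\bigl(1+(1+t)W_1(\nu_0,F)\bigr).
\]
If $\nu_0$ has a finite second moment, then $\int v^2d\nu_t+\|E(t)\|_{L^2}^2$ is constant.
\end{lem}

\begin{proof}
For an event $\mathcal A$ with $\E[\indic_{\mathcal A}V_0^2]<\infty$, set
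\[
\mathcal H(t)=\E[\indic_{\mathcal A}V_t^2]+\E[\indic_{\mathcal A}\indic_{\mathcal A'}W(X_t-X_t')].
\]
The chain rule applies, since $V_t=V'_t$ at almost every time at which $X_t=X'_t$. As $K$ is odd, it gives
\[
\dot{\mathcal H}=2\,\E[\indic_{\mathcal A}(1-\indic_{\mathcal A'})V_tK(X_t-X'_t)].
\]
Taking for $\mathcal A$ the whole space proves the second claim, because $\|E\|_{L^2}^2=\E\, W(X-X')-\int W$.

Let now $\delta=W_1(\nu_0,F)$, let $z$ of law $F$ be optimally coupled with $Z_0$, and take $\mathcal A=\{|Z_0-z|\le1\}$. Then $\PP(\mathcal A^c)\le\delta$, $\mathcal H(0)\le C$ and $|\dot{\mathcal H}|\le\delta(1+\mathcal H)^{1/2}$. Hence $\E[\indic_{\mathcal A}|V_t|]\le C(1+t\delta)$. Since $|E|\le1/2$, we also have $\E[\indic_{\mathcal A^c}|V_t|]\le C+\delta+t\delta$. Finally $W_1(\nu_t,F)\le C+\E|V_t|$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

There are seven steps. In the first five we construct a regular flow which every trajectory of $\nu$ follows within a distance $h$. In the last two we compare $\nu_t$, and then $F$, with the image of $F$ by this flow. We use a small constant $\ep_0\le1/100$ depending only on $F$, and $c_0$ is chosen after $\ep_0$. The constants $C$ depend on neither. We may assume that $Th\le1/100$.

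\step{Step 1. The regular flow and the bootstrap assumptions.}

Let $\chi$ be a fixed smooth even probability density supported in $[-1,1]$. Set $\chi_h=h^{-1}\chi(\cdot/h)$, $K_h=K*\chi_h$ and $\varphi=K-K_h$. The function $\varphi$ is odd, bounded by $1/2$ and supported in $[-h,h]$, and $\varphi'=\delta_0-\chi_h$. Let $g$, with position density $\bar\rho$, solve on $[0,T]$
\[
\partial_tg+v\,\partial_xg+\bar E\,\partial_vg=0,\qquad g_0=F,\qquad \bar E=K_h*\rho+\varphi*\bar\rho .
\]
Such a solution is obtained by Picard iteration on the field. Indeed all the iterates satisfy $|\bar E^n|\le1$, so that $g^n\le C_T\,\omega$ and the $\bar E^n$ are uniformly Lipschitz in $x$. The bound on $F'$ then gives $\|(\bar E^{n+1}-\bar E^n)(t)\|_\infty\le C_{T,h}\int_0^t\|\bar E^n-\bar E^{n-1}\|_\infty ds$. In the limit, $\bar E$ and $\partial_x\bar E$ are bounded and continuous.

We denote by $(\bar X_t(z),\bar V_t(z))$ the $C^1$ flow of $\bar E$. This field has zero mean, and
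\begin{equation}\label{eq:dec}
\bar E=S+R,\qquad S:=K_h*(\rho-\bar\rho),\qquad R:=K*\bar\rho,\qquad E-\bar E=\varphi*(\rho-\bar\rho).
\end{equation}

Fix $T_*\le T$. For $w\in\R$, let $\Gamma_w$ be the set of Lipschitz paths $\gamma$, defined on an interval $I\subset[0,T_*]$, such that $|\dot\gamma-w|\le1/T$. Define
\[
\II_w(u)=\sup_{\gamma\in\Gamma_w}\Bigl|\int_Iu(t,\gamma_t)\,dt\Bigr| .
\]
The condition on $\dot\gamma$ is invariant by translations in space and time. Therefore
\begin{equation}\label{eq:M}
\II_w(u+\GG\star u)\le M\,\II_w(u).
\end{equation}
A path $\gamma$ is called \emph{close to the flow} if $\|\gamma-\bar X(z)\|_T\le4h$ for some $z$. On $[0,T_*]$ we set
\[
A=\sup_w\II_w(\bar E),\quad
B=\sup\Bigl|\int_I\partial_x\bar E(t,\gamma_t)\,dt\Bigr|,\quad
\Delta=\operatorname{ess\,sup}\|X-\bar X(Z_0)\|_T .
\]
The supremum in $B$ is over all intervals $I\subset[0,T_*]$ and all paths close to the flow. Since $E$, $\bar E$ and $\partial_x\bar E$ are bounded, these three quantities are continuous in $T_*$, and they vanish for $T_*=0$. We assume that
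\begin{equation}\label{eq:boot}
A\le\frac{\ep_0}{MLT},\qquad B\le\frac{\ep_0}{MLT},\qquad \Delta\le h,
\end{equation}
and we shall improve these bounds by a factor $2$.

\step{Step 2. The flow is close to free transport.}

Since $A<1/T$, a continuity argument shows that $|\bar V_t(x,v)-v|\le A$. So every path close to the flow belongs to some $\Gamma_w$.

A derivative $J$ of $\bar X$ with respect to the data solves $\ddot J=\partial_x\bar E(t,\bar X_t)J$. Integrating by parts, we find $|\dot J_t-\dot J_s|\le B|J_s|+B|t-s|\sup|\dot J|$, with the supremum taken between $s$ and $t$. As $BT\le1/2$, this yields
\begin{equation}\label{eq:flow}
|\dot J_t-\dot J_s|\le2B\bigl(|J_s|+|t-s|\,|\dot J_s|\bigr),\qquad s,t\in[0,T_*].
\end{equation}
By integration along a segment of $\R^2$ at time $s$, \eqref{eq:flow} also holds for $J=\bar X(z)-\bar X(z')-j$ with $j\in\Z$. In particular,
\begin{equation}\label{eq:lip}
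\|\bar X(z)-\bar X(z')\|_T\le3|z-z'|_T,\qquad \tfrac12\le\partial_x\bar X_t\le2,\qquad|\partial_x\bar V_t|\le2B .
\end{equation}

\step{Step 3. The effect of close encounters.}

For $z=(x,v)$ and $z'=(x',v')$, let $Y=\bar X(z)-\bar X(z')$ and $u=v-v'$. The pair is \emph{fast} if $|u|\ge80h/T$, and \emph{slow} otherwise. Given $I=[s,t]\subset[0,T_*]$, define
\begin{gather*}
\mathcal E=\{\tau\in I:\dist(Y_\tau,\Z)\le21h\},\\
n_\tau=\frac{\indic_{\mathcal E}(\tau)}{\max(|u|,h/T)},\qquad \bar n=n_s+n_t+\frac1T\int_In_\tau\,d\tau .
\end{gather*}
These weights are symmetric in $(z,z')$. We integrate first in $x'$, using~\eqref{eq:lip}, and then in $v'$. For all $z$ this gives
\begin{equation}\label{eq:n}
\int(n_\tau+\bar n)\,\bigl(\indic_\Omega(z')+F(v')\bigr)\,dz'\le ChL .
\end{equation}
Let $\|\zeta\|_T\le20h$, and let $\theta$ be either $\varphi$ or $h\chi_h$. We claim that for fast pairs
\begin{equation}\label{eq:fast}
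\Bigl|\int_I\bigl[\theta(Y+\zeta)-\theta(Y)\bigr]d\tau\Bigr|\le C\Bigl(\bar n\sup|\zeta|+\int_In_\tau|\dot\zeta_\tau|\,d\tau\Bigr),
\end{equation}
and that for all pairs
\begin{equation}\label{eq:all}
\Bigl|\int_I\bigl[\theta(Y+\zeta)-\theta(Y)\bigr]d\tau\Bigr|+\Bigl|\int_I\varphi(Y+\zeta)\,d\tau\Bigr|\le Ch\,\bar n .
\end{equation}
The integrands are bounded and vanish outside $\mathcal E$. For slow pairs $|\mathcal E|\le80h\bar n$, which proves~\eqref{eq:all}.

Consider a fast pair with $\mathcal E\neq\emptyset$, and pick $\tau_0\in\mathcal E$. By~\eqref{eq:flow}, $|\dot Y_\tau-\dot Y_{\tau_0}|\le2\ep_0(|u|+|\dot Y_{\tau_0}|)$ for all $\tau\in[0,T_*]$. Since $\dot Y_0=u$, we deduce that $|\dot Y-u|\le|u|/2$. Thus $Y$ and $Y+\zeta$ are monotone, and $|\dot Y+\dot\zeta|\ge|u|/4$. Each connected component $I'$ of $\mathcal E$ has length at most $84h/|u|$. Using~\eqref{eq:flow} again, we see that the oscillation of $\dot Y+\dot\zeta$ on $I'$ is at most $Ch/T$.

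Let $\phi$ be bounded, with zero mean and supported in $[-h,h]$, and let $\beta$ be a Lipschitz path. The change of variable $y=Y+\zeta$ gives
\[
\int_{I'}\phi(Y+\zeta)\,\beta\,d\tau=\int\phi(y)\,\frac{\beta}{|\dot Y+\dot\zeta|}\,dy .
\]
If $I'$ contains $s$ or $t$, this is at most $4\|\phi\|_{L^1}(n_s+n_t)\sup|\beta|$. Otherwise the encounter is complete: $y$ covers the support of $\phi$, and $|I'|\ge h/|u|$. Since $\int\phi=0$, the integral is then bounded by $\|\phi\|_{L^1}$ times the oscillation of $\beta/|\dot Y+\dot\zeta|$. This oscillation is at most
\[
\frac C{|u|}\int_{I'}|\dot\beta|+\frac{Ch}{Tu^2}\sup|\beta|\le C\int_{I'}n_\tau\Bigl(|\dot\beta_\tau|+\frac{\sup|\beta|}T\Bigr)d\tau .
\]
Summing over the components, we obtain
\[
\Bigl|\int_I\phi(Y+\zeta)\,\beta\,d\tau\Bigr|\le C\|\phi\|_{L^1}\Bigl(\bar n\sup|\beta|+\int_In_\tau|\dot\beta_\tau|\,d\tau\Bigr).
\]
The choice $\phi=\varphi$, $\beta=1$ bounds the second term of~\eqref{eq:all}. If $\theta$ is Lipschitz, we write $\theta(Y+\zeta)-\theta(Y)=\int_0^1\theta'(Y+\alpha\zeta)\,\zeta\,d\alpha$ and take $\phi=\theta'$, $\beta=\zeta$. This gives~\eqref{eq:fast}, with a constant proportional to $\|\theta'\|_{L^1}$. The function $\varphi$ is a pointwise limit of Lipschitz functions supported in $[-h,h]$ with bounded total variation, so that it also satisfies~\eqref{eq:fast}. Finally, \eqref{eq:fast} bounds the first term of~\eqref{eq:all}.

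\step{Step 4. The field created by $\nu-g$.}

Let $\phi$ be a bounded Borel function on $\T$ with zero mean, and let $\gamma\in\Gamma_w$. For a path $Y$, set $\Psi[Y]=\int_I\phi(\gamma_t-Y_t)\,dt$, and let $\psi(z)=\Psi[\bar X(z)]$. Let $o(z)$ be a measurable function such that
\[
|\Psi[\bar X(z)+\zeta]-\psi(z)|\le o(z)\qquad\text{whenever }\|\zeta\|_T\le10h .
\]
We claim that
\begin{equation}\label{eq:dual}
\Bigl|\int_I\phi*(\rho-\bar\rho)(t,\gamma_t)\,dt\Bigr|\le C\Bigl(L\int_\Omega o\,dz+hL\|\phi\|_{L^1}+h^2\|\phi\|_\infty\Bigr).
\end{equation}

The left-hand side equals $|\E\,\Psi[X]-\int\psi F|$. Both $\nu_0$ and $F$ give a mass at most $Ch^2/T$ to $\Omega^c$, which accounts for the last term. On $\Omega$, let $\psi_r$ be the function obtained by averaging $\psi$ on each $r$-box.

If $Z_0$ lies in the $h$-box $Q$, then $\|X-\bar X(z)\|_T\le7h$ for all $z\in Q$, by~\eqref{eq:boot} and~\eqref{eq:lip}. Hence $|\Psi[X]-\psi_h(Z_0)|\le|Q|^{-1}\int_Qo$. The same bound holds for $|\psi-\psi_h|$ on $Q$. Since $\nu_0(Q)+F(Q)\le C|Q|$, it remains to estimate $\int_\Omega\psi_h\,d(\nu_0-F)$.

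By~\eqref{eq:lip}, the jump of $\psi_h$ from $Q$ to a box sharing a side with $Q$ is also at most $|Q|^{-1}\int_Qo$. For $r\le1/2$, the discrete Poincar\'e inequality in each $2r$-box then gives
\[
\|\psi_r-\psi_{2r}\|_{L^1}\le\|\psi_h-\psi_{2r}\|_{L^1}\le C\,\frac rh\int_\Omega o .
\]
By~\eqref{eq:H}, a function $f$ which is constant on the $r$-boxes satisfies $|\int_\Omega f\,d(\nu_0-F)|\le(h/r)\|f\|_{L^1}$. We apply this to each term of $\psi_h=\psi_1+\sum_r(\psi_r-\psi_{2r})$ and get the bound $h\|\psi\|_{L^1(\Omega)}+CL\int_\Omega o$.

Finally, $\|\psi\|_{L^1(\Omega)}\le CL\|\phi\|_{L^1}$. Indeed, $|\psi|\le C\|\phi\|_{L^1}/|w-v|$ for $|w-v|\ge6/T$ by Lemma~\ref{lem:av}, and $\int_\T|\psi|\,dx\le2T\|\phi\|_{L^1}$ for all $v$ by~\eqref{eq:lip}. This proves~\eqref{eq:dual}.

We first take $\phi=K_h$. If $|w-v|\ge6/T$, Lemma~\ref{lem:av} applied to $K_h'=\chi_h-1$ shows that
\begin{equation}\label{eq:Kh}
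|\Psi[\bar X(z)+\zeta]-\psi(z)|\le\frac{C\|\zeta\|_{BV}}{|w-v|}\qquad\text{whenever }\|\zeta\|_T\le1 .
\end{equation}
If $|w-v|<6/T$, we may take $o(z)=C\int_I\bigl(h+\indic_{\dist(\gamma_t-\bar X_t(z),\Z)\le11h}\bigr)dt$, whose integral in $x$ is at most $CTh$. So $\int_\Omega o\le ChL$, and
\begin{equation}\label{eq:S1}
\sup_w\II_w(S)\le ChL^2 .
\end{equation}

Next we take $\phi=\Pi\theta$ with $\theta\in\{\varphi,h\chi_h\}$, and a path such that $\|\gamma-\bar X(z_0)\|_T\le4h$. Applying~\eqref{eq:all} twice, we may choose $o(z)=Ch\,\bar n(z_0,z)$. By~\eqref{eq:n} and $\|\phi\|_{L^1}\le2h$, we obtain
\begin{equation}\label{eq:S2}
\Bigl|\int_I\theta*(\rho-\bar\rho)(t,\gamma_t)\,dt\Bigr|\le Ch^2L^2\qquad\text{for all $\gamma$ close to the flow}.
\end{equation}

\step{Step 5. The field created by $g$, and the end of the bootstrap.}

By~\eqref{eq:lip}, the flow maps the circle $\{v=a\}$ onto a graph $\{v=a+q(t,x,a)\}$, and
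\begin{equation}\label{eq:q}
\partial_tq+a\,\partial_xq=\bar E-\tfrac12\partial_x(q^2),\qquad q|_{t=0}=0,\qquad|q|\le A,\qquad|\partial_xq|\le4B .
\end{equation}
In particular $q$ has zero mean in $x$. Since $F(v)=-\int F'(a)\indic_{v<a}\,da$, we have
\begin{equation}\label{eq:bag}
g-F=-\int F'(a)\,(\indic_{v<a+q}-\indic_{v<a})\,da,\qquad\bar\rho-1=-\int F'(a)\,q\,da .
\end{equation}
The function $\sigma=K*q$ satisfies $\partial_x\sigma=q$ and $\partial_t\sigma+a\partial_x\sigma=K*\bar E-\frac12\Pi(q^2)$. We insert Duhamel's formula for $\sigma$ in $R=-\int F'(a)\sigma\,da$. After an integration by parts in $a$, the linear term becomes
\[
-\int_0^t\!\!\int(t-s)F(a)\,\bar E(s,x-(t-s)a)\,da\,ds=-G\star\bar E .
\]
Therefore
\begin{equation}\label{eq:volt}
\bar E+G\star\bar E=S+\NN,\qquad
\NN:=\frac12\int_0^t\!\!\int F'(a)\,\Pi(q^2)(s,x-(t-s)a,a)\,da\,ds .
\end{equation}

Let $\ell(u)=\min(T,1/|u|)$, so that $\int\omega(a)\ell(w-a)\,da\le CL$. To integrate $\NN$ along $\gamma\in\Gamma_w$, we fix $s$ and $a$ and integrate in $t$ first. Since $\Pi(q^2)$ has zero mean, Lemma~\ref{lem:av} applies when $|w-a|\ge6/T$. We use the trivial bound otherwise, and get
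\begin{equation}\label{eq:NL}
\II_w(\NN)\le C\int_0^{T_*}\!\!\int\omega(a)\,\ell(w-a)\,\|q(s,\cdot,a)\|_\infty^2\,da\,ds\le CLTA^2 .
\end{equation}
By~\eqref{eq:M}, \eqref{eq:S1} and~\eqref{eq:volt}, $A\le CMhL^2+C\ep_0A$. For $\ep_0$ small, it follows that
\begin{equation}\label{eq:A}
A\le CMhL^2 .
\end{equation}

Along $\gamma\in\Gamma_w$ we also have
\[
(w-a)\,q=\frac d{dt}\sigma(t,\gamma_t,a)+(w-\dot\gamma)\,q-K*\bar E+\tfrac12\Pi(q^2).
\]
The time integral of each term on the right is at most $CA$. Hence $\II_w(q(\cdot,\cdot,a))\le CA\,\ell(w-a)$, and $\II_w(\bar\rho-1)\le CAL$ by~\eqref{eq:bag}. Since $\partial_x\bar E=\chi_h*(\rho-\bar\rho)+\bar\rho-1$, estimates~\eqref{eq:S2} and~\eqref{eq:A} give
\[
B\le CMhL^3 .
\]

Finally, for any $z$, the difference $\xi=X-\bar X(z)$ satisfies
\begin{equation}\label{eq:xi}
\dot\xi_t=\dot\xi_0+\int_0^1\!\!\int_0^t\partial_x\bar E(\tau,\bar X_\tau(z)+\alpha\xi_\tau)\,\xi_\tau\,d\tau\,d\alpha+\int_0^t\varphi*(\rho-\bar\rho)(\tau,X_\tau)\,d\tau .
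\end{equation}
If $\|\xi\|_T\le4h$, the double integral is at most $B\|\xi\|_{BV}$ by~\eqref{eq:abel}. Taking $z=Z_0$ and using~\eqref{eq:S2}, we find
\[
\Delta\le4TBh+CTh^2L^2 .
\]
For $c_0$ small, these bounds on $A$, $B$ and $\Delta$ improve~\eqref{eq:boot} by a factor $2$. So \eqref{eq:boot} holds with $T_*=T$. We obtain $|V_t-V_0|\le A+h/T\le CMhL^2$, which is the second claim of the proposition.

\step{Step 6. The distance between $\nu_t$ and $g_t$.}

From now on $z=(x,v)$ is a random variable of law $F$, coupled with $Z_0$ optimally for $W_1$. We choose the lifts so that $|X_0-x|$ is the distance on $\T$, and set
\[
d=|Z_0-z|_T,\qquad D=\E\,d\le2T\,W_1(\nu_0,F),\qquad\xi=X-\bar X(z).
\]
By~\eqref{eq:boot} and~\eqref{eq:lip}, $\|\xi\|_T\le3d+h$. A particle is \emph{good} if $d\le h$, and then $\|\xi\|_T\le4h$. The other particles are \emph{bad}. They satisfy $\|\xi\|_T\le4d$ and have total mass at most $D/h$.

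The last term of~\eqref{eq:xi} is the expectation, with respect to the primed variables, of
\[
\Xi=\int_0^t\bigl[\varphi(X_\tau-X'_\tau)-\varphi(X_\tau-\bar X_\tau(z'))\bigr]d\tau .
\]
We bound $\E[\indic_{d\le h}|\Xi|]$ by distinguishing three cases, with the notation of Step 3.

\begin{itemize}
\item \emph{Both particles are good and $(z,z')$ is fast.} The integrand equals $\varphi(Y+\xi-\xi')-\varphi(Y+\xi)$. By~\eqref{eq:fast},
\[
|\Xi|\le C\bar n\,(\sup|\xi|+\sup|\xi'|)+C\int_0^tn_\tau(|\dot\xi_\tau|+|\dot\xi'_\tau|)\,d\tau .
\]
We integrate the terms containing $\xi$ in $z'$ first, and the others in $z$ first. By~\eqref{eq:n}, the contribution is at most $ChL\,\E\|\xi\|_{BV}$.

\item \emph{Both particles are good and $(z,z')$ is slow.} The integrand is bounded by
\[
C\indic_{\dist(Y_\tau,\Z)\le2|\xi_\tau|}+C\indic_{\dist(Y_\tau,\Z)\le2|\xi'_\tau|}+\frac Ch(|\xi_\tau|+|\xi'_\tau|)\indic_{\mathcal E}(\tau).
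\]
Given one of the particles, the probability that the pair is slow and that $\dist(Y_\tau,\Z)\le r$ is at most $Crh/T$. So the contribution is at most $Ch\,\E\|\xi\|_{BV}$.

\item \emph{The primed particle is bad.} We still have $\|X'-\bar X(Z'_0)\|_T\le h$. The second term of~\eqref{eq:all} then gives $|\Xi|\le Ch\,\bigl(\bar n(z,Z'_0)+\bar n(z,z')\bigr)$. Integrating in $z$ first, we get a contribution at most $Ch^2L\cdot D/h$.
\end{itemize}

We use~\eqref{eq:xi} for good particles and $T|\dot\xi_t|\le4d$ for bad ones. This gives
\[
T\,\E|\dot\xi_t|\le CD+CT(B+hL)\,\E\|\xi\|_{BV}.
\]
Now $\|\xi\|_{BV}\le d+2\int_0^T|\dot\xi|$, and $T(B+hL)\le\ep_0+c_0$ is small. We conclude that $\E\|\xi\|_{BV}+T\,\E|\dot\xi_t|\le CD$. In particular
\begin{equation}\label{eq:nug}
W_1(\nu_t,g_t)+\|S(t)\|_{L^1}\le CD .
\end{equation}

\step{Step 7. The distance between $g_t$ and $F$.}

We first show that the quadratic quantity
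\[
U:=\int_0^T\!\!\int\omega(a)\,\|q(s,\cdot,a)\|_\infty^2\,da\,ds
\]
is at most $D$. Define
\[
\Theta(w)=\E\bigl[(d+\|\xi\|_{BV})\bigl(\ell(w-v)+\ell(w-V_0)\bigr)\bigr].
\]
By Step 6, $\int\omega\,\Theta\le CLD$.

Let $(\gamma^y)_{y\in\T}$ be paths of $\Gamma_w$ on a common interval $I$. Assume that for each $t$ the image of $dy$ by $y\mapsto\gamma^y_t$ has a density bounded by $2$. We claim that
\begin{equation}\label{eq:fam}
\int_\T\Bigl|\int_IS(t,\gamma^y_t)\,dt\Bigr|\,dy\le C\,\Theta(w).
\end{equation}
We write $S(t,\cdot)=\E[K_h(\cdot-X_t)-K_h(\cdot-\bar X_t(z))]$ and argue for each particle. If $\|\xi\|_T\le1$ and $|w-v|\ge6/T$, we use~\eqref{eq:Kh}. If $\|\xi\|_T\le1$ and $|w-v|<6/T$, we integrate in $y$ first and get $CT\sup|\xi|$. If $\|\xi\|_T>1$, then $d\ge1/4$, and we bound the two terms separately by $C\ell(w-V_0)$ and $C\ell(w-v)$, using Lemma~\ref{lem:av}. This proves~\eqref{eq:fam}.

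Applied to the translates of a path, \eqref{eq:fam} gives $\II_w(G\star S)\le C\Theta(w)$, because $\int\|G(t)\|_\infty dt<\infty$. By~\eqref{eq:volt}, $R+G\star R=\NN-G\star S$. Hence $\II_w(R)\le CM(\II_w(\NN)+\Theta(w))$. Moreover
\[
q(t,\bar X_t(y,a),a)=\int_0^t(S+R)(\tau,\bar X_\tau(y,a))\,d\tau .
\]
Applying~\eqref{eq:fam} to $\gamma^y=\bar X(y,a)$, we get $\|q(t,\cdot,a)\|_{L^1}\le CM(\II_a(\NN)+\Theta(a))$. The first inequality of~\eqref{eq:NL} then yields
\[
\int\omega(a)\,\|q(t,\cdot,a)\|_{L^1}\,da\le CML\,(U+D).
\]
Since $q(t,\cdot,a)$ vanishes somewhere, \eqref{eq:q} implies $\|q\|_\infty^2\le2\int|q\,\partial_xq|\,dx\le8B\|q\|_{L^1}$. Thus $U\le CMLTB\,(U+D)\le C\ep_0(U+D)$, and $U\le D$ for $\ep_0$ small.

It follows that $\|\NN(t)\|_{L^1}\le CD$. By~\eqref{eq:volt} and~\eqref{eq:nug},
\begin{equation}\label{eq:EL1}
\|\bar E(t)\|_{L^1}\le CMD,\qquad t\le T .
\end{equation}

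Let $\psi$ be a $1$-Lipschitz function on $\T\times\R$. By~\eqref{eq:bag}, and because $q$ has zero mean,
\[
\int\psi\,(g_t-F)=-\iint F'(a)\,\Pi\psi(x,a)\,q(t,x,a)\,dx\,da+O\Bigl(\iint\omega\,q^2\,dx\,da\Bigr).
\]
The error is at most $CBML(U+D)\le CD$. In the main term we insert Duhamel's formula for~\eqref{eq:q}. After an integration by parts in $x$, the term $\partial_x(q^2)$ contributes at most $CU$. There remains
\[
-\int_0^t\!\!\int\bar E(s,x)\,P(t-s,x)\,dx\,ds,\qquad P(\tau,x):=\int F'(a)\,\Pi\psi(x+\tau a,a)\,da .
\]
The function $P$ is bounded and has zero mean. Let $\psi_k(a)$ be the Fourier coefficients of $\psi(\cdot,a)$. For $k\ne0$, those of $P(\tau,\cdot)$ are $\widehat{F'\psi_k}(-k\tau)$, and the functions $F'\psi_k$ are uniformly bounded in $H^1(\R)$. By the Cauchy-Schwarz inequality,
\[
\int_1^\infty\|P(\tau)\|_\infty\,d\tau\le\sum_{k\ne0}\frac1{|k|}\int_{|y|\ge|k|}|\widehat{F'\psi_k}(y)|\,dy\le C\sum_{k\neq0}|k|^{-3/2}\le C .
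\]
With~\eqref{eq:EL1} and the Kantorovich duality, we obtain $W_1(g_t,F)\le CMD$. Together with~\eqref{eq:nug}, this proves the proposition. \qed

\subsection{Proof of Theorem~\ref{thm:main} and of Corollary~\ref{cor:chaos}}

We first show that, for any $F$, the assumption~\eqref{eq:H} holds as soon as
\begin{equation}\label{eq:WH}
Th\le c,\qquad W_p(\nu_0,F)\le c\,h^{1+2/p}\,T^{-1-1/p}.
\end{equation}
Let $\kappa=1/(16\|F\|_\infty+2)$, and couple $Z_0$ with $z$ of law $F$ optimally for $W_p$. By Markov's inequality, or trivially if $p=\infty$, we have $\PP(|Z_0-z|_T>\kappa h)\le h^2/(2T)$. The points within $|\cdot|_T$-distance $\kappa h$ of the boundary of an $r$-box $Q$ fill an area at most $8\kappa hr/T$. So
\[
|\nu_0(Q)-F(Q)|\le\frac{h^2}{2T}+\frac{hr}{2T},\qquad\nu_0(\Omega^c)\le\frac{h^2}{2T}+Ch^3,
\]
which gives~\eqref{eq:H}.

If $F$ is Penrose stable, $M$ is bounded independently of $T$. For an integer $T\ge3$, choose $h$ within a factor $2$ of $c_1T^{-1}(\log T)^{-4}$. For $c_1$ small we have $M^2ThL^4\le c_0$, and \eqref{eq:small} with a small enough constant implies~\eqref{eq:WH}. Proposition~\ref{prop:key} then gives $W_1(\nu_t,F)\le CT\,W_1(\nu_0,F)$ for $t\le T$. The right-hand side of~\eqref{eq:small} decreases with $T$. After reducing $c$, we may therefore use this bound with $\max(3,\lceil t\rceil)$ in place of $T$. This proves Theorem~\ref{thm:main}.

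For the corollary, choose $h$ within a factor $2$ of $C_1(T\log N/N)^{1/2}$. An $r$-box satisfies $F(Q)\le Cr^2/T$, and $F(\Omega^c)\le Ch^3$. By Bernstein's inequality, each condition in~\eqref{eq:H} fails for $\mu_0^N$ with probability at most $2\exp(-cNh^2/T)$. There are at most $CN^2$ conditions. For $C_1$ large, they all hold with probability at least $1-1/N$. Finally $ThL^4\le CC_1T^{3/2}N^{-1/2}(\log N)^{9/2}$ is small in the stated range of $T$, and Proposition~\ref{prop:key} applies. \qed

\subsection{Proof of Theorem~\ref{thm:opt}}

The first step proves i) by linearization, and the next three prove ii). There we remove a mass $m$ from $F$ and put it on a curve, changing only its velocities. The curve collapses to a point charge, like the electron sheets of Majda, Majda and Zheng \cite{MMZ}. This charge then expels the hole left in $F$ with an acceleration of order $m$.

\step{Step 1. Linearization on a fixed time interval.}

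Let $\nu^\ep$ be the classical solutions with $C^1$ data $\nu_0^\ep\le C\omega$, and assume that $\nu^\ep_0=F+\ep f+o(\ep)$ in $L^1$. The difference $\nu^\ep-F$ is transported by the flow of $E^\ep$ with the source $-E^\ep F'$, and $\|E^\ep\|_\infty\le\frac12\|\nu^\ep-F\|_{L^1}$. By Gronwall's lemma, both norms are $O(\ep)$ on $[0,T]$. So the flow is within $O(\ep)$ of free transport, and Duhamel's formula gives, in $L^\infty(0,T;L^1(\T))$,
\begin{equation}\label{eq:linz}
E^\ep+G\star E^\ep=\ep S_f+o(\ep),\qquad S_f(t):=K*\int f(\cdot-tv,v)\,dv .
\end{equation}
Take for $\nu^\ep_0$ the image of $F$ by $(x,v)\mapsto(x,v+\ep\sin2\pi(x+Tv))$. Then $W_\infty(\nu_0^\ep,F)\le\ep$ and $S_f(T,x)=-T\sin2\pi x$. Since $G\in L^1$, we get $\sup_{t\le T}\|E^\ep(t)\|_{L^1}\ge cT\ep$ for $\ep$ small. Point i) follows from~\eqref{eq:EW}.

\step{Step 2. Construction of a collapsing sheet.}

Let $F$ be the Maxwellian. We fix below a small absolute constant $\ep$, and we take $m$ small in terms of $\ep$. Set
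\[
t_1=\ep m^{-1/3},\qquad t_2=\frac{m^{-1/2}}{600},\qquad\eta=\frac{10}{t_1^2}.
\]
Note that $2mt_1\le\eta\le1$. Let $\beta(t)=C_2\min(\eta,mt_1^2/t)$ for $t\le t_1$ and $\beta(t)=2$ afterwards, where $C_2$ is an absolute constant chosen before $\ep$. Let $\mathcal B$ be the closed convex set of continuous functions $H$ on $[0,t_2]\times\T$ which are odd in $x$ and satisfy $|H|\le m$ and $|\partial_xH|\le\beta(t)$.

Given $H\in\mathcal B$ and $|\alpha|\le m/2$, we solve backward on $[0,t_1]$
\[
\ddot Y^\alpha=\alpha-mY^\alpha+H(t,Y^\alpha),\qquad Y^\alpha_{t_1}=\dot Y^\alpha_{t_1}=0,
\]
and we set $Y^\alpha_t=0$ for $t\ge t_1$. Bounding the minimum in $\beta$ by the geometric mean, we see that
\[
t_1\int_0^{t_1}(\beta+m)\,dt\le7C_2\,\ep^{3/2}+mt_1^2\le\frac14
\]
for $\ep$ and $m$ small. The quotient $J=(Y^\alpha-Y^{\alpha'})/(\alpha-\alpha')$ therefore satisfies $|J_t-\frac12(t_1-t)^2|\le\frac14\sup_{[t,t_1]}|J|$. Hence
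\begin{equation}\label{eq:mono}
\tfrac14(t_1-t)^2\le J_t\le(t_1-t)^2,\qquad t\le t_1 .
\end{equation}

Let $f^+_t$ be the image of $d\alpha$ by $(Y^\alpha_t,\dot Y^\alpha_t)$, and $\rho^+_t$ its position marginal. Since $Y^\alpha_t$ is odd and increasing in $\alpha$ for $t<t_1$, we have $K*\rho^+_t(Y^\alpha_t)=\alpha-mY^\alpha_t$. So the $Y^\alpha$ are trajectories of the field
\[
E:=H+K*\rho^+,\qquad|E|\le2m .
\]
This remains true after $t_1$, because $E(t,0)=0$. By~\eqref{eq:mono}, $\rho^+_0\le4/t_1^2$, and $f_0^+$ is supported in $\{|x|\le mt_1^2,\ |v|\le\eta\}$. We define the hole by
\[
f^-_0(x,v)=\rho^+_0(x)\,\frac{\indic_{|v|\le\eta}}{2\eta}\le\frac15\,\indic_{|v|\le1}\le F(v).
\]

The field $E$ is bounded and has bounded variation in $x$, uniformly in time. By \cite{Bou,Amb}, the linear Vlasov equation with this field has a unique bounded solution for each bounded datum, and this solution is transported by a measure preserving flow. Let $g$ and $f^-$ be the solutions with data $F$ and $f_0^-$. Their densities $\bar\rho$ and $\rho^-$ are even, and $0\le f^-\le g$. Let $\mathcal TH$ be the truncation of $K*(\bar\rho-\rho^-)$ at the levels $\pm m$.

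We check that $\mathcal TH\in\mathcal B$. Velocities change by at most $2mt$, so that $|\bar\rho-1|\le Cmt$. For $t\le t_1$, the support of $f_t^-$ lies in $\{|v|\le2\eta,\ |x-tv|\le2mt_1^2\}$, and $\eta t_1$ is small. Hence $\rho^-\le C\min(\eta,mt_1^2/t)$. These constants are absolute. Since
\[
\partial_xK*(\bar\rho-\rho^-)=\bar\rho-1-\rho^-+m,
\]
we obtain $|\partial_x\mathcal TH|\le\beta$ on $[0,t_1]$ for $C_2$ large. After $t_1$ we use $0\le\bar\rho-\rho^-\le2$.

The currents of $g$ and $f^-$ are bounded, so that $\mathcal TH$ is also uniformly Lipschitz in time. Thus $\mathcal T(\mathcal B)$ is relatively compact for the uniform norm. If $H_n\to H$ uniformly, then the paths $Y^\alpha$ converge uniformly, the fields $E$ converge in $L^1$, and the data $f_0^-$ converge weakly-$*$ in $L^\infty$. By uniqueness, $g$ and $f^-$ converge weakly-$*$, and so $\mathcal TH_n\to\mathcal TH$. Schauder's theorem provides a fixed point, for which we set
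\[
\nu=g-f^-+f^+ .
\]
The probability $\nu_0$ is obtained from $F$ by changing the velocities of a mass $m$ by at most $2\eta$. Therefore
\begin{equation}\label{eq:cost}
0<W_p(\nu_0,F)\le2\eta\,m^{1/p}\le C\,m^{2/3+1/p}.
\end{equation}

\step{Step 3. The truncation is not active.}

Let $[0,t_*]\subset[0,t_2]$ be the largest interval on which
\begin{equation}\label{eq:resp}
\|K*\bar\rho_t\|_\infty\le m/256 .
\end{equation}
The left-hand side is continuous and vanishes at $t=0$. Since $|K*\rho^-|\le m/2$, there is no truncation on $[0,t_*]$, and $\nu$ solves~\eqref{eq:VP} there. As $E(0)=0$, the conservation of energy in Lemma~\ref{lem:crude} gives
\[
\int v^2(g_t-F)\le\int v^2f^-_t+\int v^2df^+_0\le2m(\eta+2mt)^2 .
\]
The flow preserves $\int g\log g$, so the left-hand side equals $2\int g_t\log(g_t/F)$. By Pinsker's inequality,
\[
\|K*\bar\rho_t\|_\infty\le\tfrac12\|g_t-F\|_{L^1}\le\sqrt m\,(\eta+2mt_2)=\frac m{300}+O(m^{7/6}).
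\]
Hence $t_*=t_2$ for $m$ small. We extend $\nu$ after $t_2$ by any measure solution.

\step{Step 4. The expulsion of the hole.}

For $t\in[t_1,t_2]$, the density $\rho^-_t$ is supported in $|x|\le mt_1^2+\eta t+mt^2\le1/4$. It is even and has mass $m$, while $\rho^+_t=m\delta_0$. A direct computation gives, for $0<|x|\le1/4$,
\[
\sign(x)\,K*(\rho^+_t-\rho^-_t)(x)=\frac12\int_{|y|>|x|}\rho^-_t(y)\,dy .
\]
With~\eqref{eq:resp}, it follows that
\begin{equation}\label{eq:push}
\sign(x)\,E(t,x)\ge\frac12\int_{|y|>|x|}\rho^-_t(y)\,dy-\frac m{256}.
\end{equation}
Let $\mathcal M(t)=\int|x|\,\rho^-_t\,dx$. Along a trajectory, $\frac{d^2}{dt^2}|X|\ge\sign(X)\ddot X$ in the sense of distributions. Integrating~\eqref{eq:push} against $\rho_t^-$, we find
\[
\ddot{\mathcal M}\ge\frac{m^2}4-\frac{m^2}{256}\ge\frac{m^2}8,\qquad\dot{\mathcal M}(t_1^+)\ge-2m\eta .
\]
Suppose that $t=\Lambda m^{-1/3}\le t_2$, with $\Lambda$ larger than an absolute constant. Then $\mathcal M(t)\ge m^2t^2/32$, and $\rho^-_t$ is supported in $|x|\le2mt^2$. We integrate~\eqref{eq:push} over this interval and use~\eqref{eq:EW}:
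\[
2W_1(\nu_t,F)\ge\mathcal M(t)-\frac{m^2t^2}{64}\ge\frac{m^2t^2}{64}=\frac{\Lambda\,t}{64}\,m^{5/3}.
\]
Given $\Lambda$ and $T\ge C\Lambda^3$, we choose $m=(\Lambda/T)^3$. For $C$ large, $m$ is small and $T\le t_2$. The last inequality and~\eqref{eq:cost} prove ii). \qed

\subsection{Proof of Theorem~\ref{thm:glob}}

Write $\delta_t=W_1(\nu_t,F)$. Let first $F$ be Penrose stable and $t\ge3$. If $\delta_0\le c\,t^{-5}(\log t)^{-12}$, we apply Theorem~\ref{thm:main} with $p=1$. Otherwise Lemma~\ref{lem:crude} gives $\delta_t\le C(\delta_0^{-1}+1+t)\,\delta_0\le Ct^5(\log t)^{12}\delta_0$.

Let now $F$ be arbitrary and $\lambda>\lambda_F$. By Lemma~\ref{lem:res}, $MTe^{-\lambda T}\to0$ as $T\to\infty$. Fix $T$ so large that the factor $CMT$ of Proposition~\ref{prop:key} is at most $e^{\lambda T}$, and then fix $h$ small. By~\eqref{eq:WH}, there is $\delta_*>0$ such that
\[
\delta_s\le\delta_*\quad\Longrightarrow\quad\sup_{s\le t\le s+T}\delta_t\le e^{\lambda T}\delta_s .
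\]
We iterate this bound until the first $n$, if any, for which $\delta_{nT}>\delta_*$. For $t\ge nT$, Lemma~\ref{lem:crude} gives $\delta_t\le C(\delta_*^{-1}+1+t)\,\delta_{nT}$. In all cases $\delta_t\le C_\lambda(1+t)e^{\lambda t}\delta_0$. Hence $\limsup t^{-1}\log\mathcal C(t)\le\lambda_F$.

The translates of $F$ in velocity are stationary, so that $\mathcal C(t)\ge1$. This settles the case $\lambda_F=0$. If $\mathcal D(k,\lambda)=0$ with $\re\lambda>0$, set
\[
b(t,x,v)=\re\frac{e^{\lambda t+2\pi ikx}}{\lambda+2\pi ikv}.
\]
Since $\mathcal D(k,\lambda)=1+\int F(v)(\lambda+2\pi ikv)^{-2}dv$, the function $-F'b$ solves the linearized equation, with the field $\re e^{\lambda t+2\pi ikx}$. Let $\nu_0^\ep$ be the probability density proportional to $F(v-\ep b(0,x,v))$. Then $W_1(\nu_0^\ep,F)\le C_{k,\lambda}\,\ep$. For fixed $t$, \eqref{eq:linz} and Lemma~\ref{lem:res} give $E^\ep(t)=\ep\re e^{\lambda t+2\pi ikx}+o(\ep)$ in $L^1$. By~\eqref{eq:EW}, $\mathcal C(t)\ge c_{k,\lambda}\,e^{t\re\lambda}$. Taking the supremum over the zeros, we get $\liminf t^{-1}\log\mathcal C(t)\ge\lambda_F$. \qed

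\end{document}
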